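# Optimal-order prophet inequalities and contention resolution for $k$-fold matroid unions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon, Gravin, Pollner, Rubinstein, Wang, Weinberg and Zhang proved a $(1-O(\sqrt{\log k/k}))$-competitive prophet inequality for the $k$-fold union of any matroid, and asked whether the logarithm can be removed. We show that it can. We obtain the optimal order $1-O(1/\sqrt k)$ in their strongest model, where the adversary chooses the arrival order knowing all values and all coins. We also construct a $(1-1/\sqrt k)^2$-selectable online contention resolution scheme against the online adaptive adversary. Finally, we determine the best exponent in their bicriterion concentration inequality.

## 1. Introduction

Let $M$ be a matroid on $E$ with rank function $r$. A set is independent in the *$k$-fold union* $M^k$ if it is a union of $k$ independent sets of $M$. For a set function $g$, write
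$$P(g)=\{z\in\mathbb R_{\ge0}^E:\ z(T)\le g(T)\text{ for all }T\subseteq E\}.$$
We identify sets with indicator vectors, so $A(T)=|A\cap T|$. By Edmonds' covering theorem [Edm65], $A$ is independent in $M^k$ if and only if $A\in P(kr)$.

In the *prophet problem*, elements have independent values $v_e\ge0$ with known distributions and finite means. They arrive one at a time and are accepted or rejected irrevocably. The accepted set must be independent in $M^k$. We compare with the *ex-ante benchmark*
$$\mathrm{EA}=\max\Big\{\sum_e\mathbb E[v_e\alpha_e(v_e)]:\ \alpha_e:\mathbb R_{\ge0}\to[0,1],\ \ (\mathbb E\,\alpha_e(v_e))_e\in P(kr)\Big\}.$$
This is at least the expected offline optimum: let $\alpha_e(v_e)$ be the conditional probability that the optimum contains $e$.

In an *online contention resolution scheme* (OCRS), we are given $x\in P(kr)\cap[0,1]^E$. Each $e$ is active independently with probability $x_e$, and only active elements may be accepted. The scheme is *$c$-selectable* if every $e$ is accepted with probability at least $cx_e$.

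A *fixed-order* adversary chooses the order in advance. An *online* adversary chooses each next element knowing the whole past. An *almighty* adversary knows all values and all of the algorithm's coins in advance.

### Previous results

For $k$-uniform matroids, which are the case where $M$ has rank one, the optimal ratio is $1-\Theta(1/\sqrt k)$ [HKS07, Ala14, JMZ22]. Azar, Kleinberg and Weinberg [AKW14] attain this order against the almighty adversary. Dinev and Weinberg [DW24] show that against the almighty adversary an OCRS must lose $\Omega(\sqrt{\log k/k})$.

For arbitrary matroids the optimal ratio is $1/2$ [KW12]. Abdi, Banihashem, Hajiaghayi and Mittal [ABHM26] recently attained it against the almighty adversary.

For general $k$-fold unions, Alon et al. [AGP+25] give an OCRS and a prophet inequality with guarantee $1-O(\sqrt{\log k/k})$ against the almighty adversary. They leave $1-O(1/\sqrt k)$ as an open question. To my knowledge, theirs is the best previous asymptotic bound for each of the three adversaries.

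### New results

**Theorem 1.** There is an absolute constant $C$ such that, for every matroid $M$, every $k\ge1$ and all value distributions, some online algorithm for $M^k$ satisfies
$$\mathbb E\Big[\min_{\text{orders }\pi}\mathrm{ALG}(\pi)\Big]\ \ge\ \Big(1-\frac C{\sqrt k}\Big)\mathrm{EA}.$$
The expectation is over the values and the algorithm's coins. For explicit rational distributions of finite support, the algorithm runs in polynomial time given an independence oracle for $M$.

By [DW24], Theorem 1 cannot be obtained from an OCRS against the almighty adversary, which is the route taken in [AGP+25]. Against the online adversary, the logarithm can be removed from the OCRS as well.

**Theorem 2.** Every $k$-fold matroid union has an OCRS against the online adversary with selectability
$$(1-1/\sqrt k)^2\ \ge\ 1-2/\sqrt k .$$
More generally, let $M_1,\dots,M_p$ be matroids on $E$ with rank functions $r_1,\dots,r_p$, where $p\le k$. For every $x\in[0,1]^E\cap\bigcap_iP(kr_i)$, the intersection of $M_1^k,\dots,M_p^k$ has a $(1-\sqrt{p/k})^2$-selectable OCRS against the online adversary. The same ratios hold for the prophet problem against that adversary.

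Theorem 2 is an existence statement, with no claim about running time. I do not determine the best leading constant in either theorem.

The order $1/\sqrt k$ is optimal, already for a fixed order [HKS07]. For example, present to a $k$-uniform matroid $k$ elements of value $1$, followed by $k$ elements with values uniform in $\{0,2\}$. If $N$ of the latter have value $2$, the prophet gets $k+N$. A gambler who leaves $c$ slots for the second half gets at most $k+N-|N-c|$, and $\mathbb E|N-c|=\Omega(\sqrt k)$.

The optimal loss for $k$-fold unions is therefore now known up to constants in all of these models:

| Problem | Previous upper bound | Optimal loss |
|---|---|---|
| Prophet, any of the three adversaries | $O(\sqrt{\log k/k})$ | $\Theta(1/\sqrt k)$, by Theorem 1 |
| OCRS, fixed-order or online | $O(\sqrt{\log k/k})$ | $\Theta(1/\sqrt k)$, by Theorem 2 |
| OCRS, almighty | $O(\sqrt{\log k/k})$ | $\Theta(\sqrt{\log k/k})$, by [AGP+25, DW24] |

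Our proofs do not use the bicriterion concentration inequality of [AGP+25]. As a side result, Theorem 3 in Section 6 gives its sharp form.

### Methods and credit

Theorem 1 uses a cascade of greedy filters, one for each scale of values. The number of elements rejected by a filter is bounded, for all orders at once, by a discrepancy over flats. Theorem 2 reweights a product measure by a matroid analogue of $\det(kI-X)$, which turns out to be convex in each coordinate.

Several ingredients are borrowed:

- Selection in a chain of minors is used in [FSZ16]. Weighted principal partitions [Fuj80] are used for prophet inequalities in [KP26, MNV26, ABHM26].
- Reserving capacity with a sample is in the spirit of [AKW14].
- Section 3 uses Dudley's chaining method and the sampling argument of [KKT95].
- The minimax step follows [LS18]. Describing a scheme by an order-independent output law is the stationary OCRS viewpoint of [ANN26].

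Throughout, $C$ denotes an absolute constant that may change from line to line. Loops are deleted.

## 2. Matroid tools

Write $g(T\mid H)=g(T\cup H)-g(H)$. For a chain $H_0\subseteq\dots\subseteq H_m$ with blocks $E_j=H_j\setminus H_{j-1}$, submodularity gives
$$\sum_j r(T\cap E_j\mid H_{j-1})\le r(T\mid H_0)\le r(T).\tag{1}$$
So if we choose a set independent in the $c$-fold union of each minor $(M/H_{j-1})|E_j$, the union of these sets is independent in $M^c$.

**Lemma 1 (greedy).** Let $g$ be integer-valued and submodular, with $g(\emptyset)=0$ and $g(\operatorname{cl}T)=g(T)$ for all $T$. Let $s\in P(g)$ be integral. Start with $A=\emptyset$, offer the elements of a set $X$ in any order, and add $e$ to $A$ whenever $s+A+1_e\in P(g)$. Then the number of rejected elements is
$$\max_T\big(s(T)+X(T)-g(T)\big),$$
and the maximum is attained at a flat.

*Proof.* Let $A$ be the final set. For every $T$,
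$$|X\setminus A|\ge X(T)-A(T)\ge s(T)+X(T)-g(T).$$
Call $T$ tight if $s(T)+A(T)=g(T)$. By integrality, every rejected element lies in a tight set. Unions and closures of tight sets are tight. Hence some tight flat contains all rejected elements, and for it both inequalities are equalities. ∎

**Lemma 2 (principal partition).** Let $h$ be submodular, with $h(\emptyset)=0$ and $h(T)>0$ for $T\neq\emptyset$. Let $u\in\mathbb R^E_{>0}$. There are a chain $\emptyset=H_0\subset\dots\subset H_m=E$ with blocks $E_j$, and numbers $\tau_1\ge\dots\ge\tau_m>0$, such that
$$u(T)\le\tau_j\,h(T\mid H_{j-1})\quad\text{for }T\subseteq E_j,$$
with equality for $T=E_j$.

*Proof.* Let $E_j$ minimize $h(T\mid H_{j-1})/u(T)$ over nonempty $T\subseteq E\setminus H_{j-1}$, and call the minimum $1/\tau_j$. The first minimum is positive. The minima are nondecreasing, because for $T\subseteq E\setminus H_j$,
$$h(T\mid H_j)=h(T\cup E_j\mid H_{j-1})-h(E_j\mid H_{j-1})\ge u(T)/\tau_j.\qquad∎$$

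For $a\in\mathbb R_{\ge0}^E$ and $t\ge0$, define
$$N_t(a)=\max_T\big(a(T)-t\,r(T)\big).$$
The maximizers are closed under union and closure. So there is a largest maximizer $F_t(a)$, and it is a flat. For integer $t$, Lemma 1 says that greedy selection from $X$ in $M^t$ rejects exactly $N_t(X)$ elements.

**Lemma 3.**

1. If $t'\le t$, then $F_t(a)\subseteq F_{t'}(a)$.
2. The right derivative of $s\mapsto N_t(a+s1_e)$ is the indicator of $e\in F_t(a+s1_e)$. This indicator is nondecreasing in $s$.
3. If $0\le s\le t$ and $e\in F_t(a+s1_e)$, then $e\in F_{t-s}(a)$.
4. If $z\le a$, $z\in P(tr)$ and $z(T)=t\,r(T)$, then $T\subseteq F_t(a)$.

*Proof.* If $F=F_t(a)$, comparing $F$ with $F\cup T$ shows that
$$a(T\setminus F)\ge t\,r(T\mid F)\quad\Longrightarrow\quad T\subseteq F.\tag{2}$$
If $T=F_t(a')$ and $F$ is any set, comparing $T$ with $T\cap F$ shows that
$$a'(T\setminus F)\ge t\big(r(T)-r(T\cap F)\big)\ge t\,r(T\mid F).\tag{3}$$
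Together these give part 1. Part 2 holds because $N_t$ is a maximum of finitely many affine functions, and hence is convex.

For part 3, let $T=F_t(a+s1_e)$ and $F=F_{t-s}(a)$, and suppose $e\notin F$. Since $F$ is a flat, $r(T\mid F)\ge1$. By (3),
$$a(T\setminus F)\ge t\,r(T\mid F)-s\ge(t-s)\,r(T\mid F).$$
Now (2) gives $T\subseteq F$, a contradiction.

For part 4, let $F=F_t(a)$. Then $a(T\setminus F)\ge z(T)-z(T\cap F)\ge t\,r(T\mid F)$, so (2) applies. ∎

## 3. Discrepancy over flats

**Lemma 4.** Let $M$ be a loopless matroid with $n$ elements, let $\sigma_e$ be independent uniform signs, and let $\beta>0$. Then
$$\mathbb E\max_{T\text{ flat}}\big(\sigma(T)-\beta r(T)\big)\le Cn/\beta.$$
If $|T|\le m\,r(T)$ for all $T$, the same expectation is also at most $Cmn/\beta^3$.

*Proof.* **Packing.** Let $d\ge1$ be an integer and $0<\eta\le n$. We claim that a family $\mathcal T$ of flats of rank at most $d$, with pairwise Hamming distances greater than $\eta$, satisfies
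$$|\mathcal T|\le(22n/\eta)^d.\tag{4}$$

Put each element in a set $Q$ independently with probability $q=\min(1,4d/\eta)$. For $T\in\mathcal T$, let $T_Q=\operatorname{cl}(T\cap Q)\subseteq T$. Scan $T$, and call an element new if it is not spanned by the earlier elements of $T\cap Q$. Each new element raises the rank with probability $q$, so the expected number of new elements is at most $d/q$. All elements of $T\setminus T_Q$ are new, and $T_Q=T$ when $q=1$. Hence $\mathbb E|T\setminus T_Q|\le\eta/4$.

Call $T$ good if $|T\setminus T_Q|\le\eta/2$. This has probability at least $1/2$. Distinct good flats have distinct $T_Q$, and each $T_Q$ is spanned by at most $d$ elements of $Q$. Therefore
$$\frac{|\mathcal T|}2\le\sum_{j\le d}\frac{(nq)^j}{j!}\le\Big(\frac{4n}\eta\Big)^d\exp(d),$$
which proves (4).

**Chaining.** For $1\le s\le n$, let $Z(d,s)$ be the maximum of $|\sigma(T)|$ over flats of rank at most $d$ and size at most $s$. Put $\eta_t=s2^{-t}$. For each $t\ge1$, choose a maximal subfamily of these flats with pairwise distances greater than $\eta_t$, and let $\pi_tT$ be a member nearest to $T$. Put $\pi_0T=\emptyset$. Then $\pi_tT$ is within distance $\eta_t$ of $T$, and equals $T$ once $\eta_t<1$.

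The increment $\sigma(\pi_tT)-\sigma(\pi_{t-1}T)$ is a sum of at most $3\eta_t$ independent signs. By (4), at most $(22n/\eta_t)^{2d}$ different increments occur at step $t$. By Hoeffding's inequality and a union bound, the largest absolute value among at most $K\ge2$ sums, each of at most $v$ independent signs, has $L^8$ norm at most $C\sqrt{v\log K}$. Using $\log z\le\sqrt z$, we get
$$\|Z(d,s)\|_8\le C\sum_{t\ge1}\sqrt{\eta_t\,d\log(22n/\eta_t)}\le C\sqrt d\,(sn)^{1/4}.\tag{5}$$

**Summing over ranks.** Let $Z_d=Z(d,n)$. Grouping the nonempty flats by rank in $(d/2,d]$ gives
$$\max_{T\text{ flat}}\big(\sigma(T)-\beta r(T)\big)\le\sum_{d=1,2,4,\dots}(Z_d-\beta d/2)^+ .$$
Apply (5) with $s=n$ in general, and with $s=\min(n,md)$ under the extra hypothesis. The result is
$$\|Z_d\|_8\le C\beta d\,(d_0/d)^\gamma,$$
where $(\gamma,d_0)=(\tfrac12,\,n/\beta^2)$ in the first case and $(\gamma,d_0)=(\tfrac14,\,mn/\beta^4)$ in the second.

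For $Z\ge0$ and $t>0$ we have $\mathbb E(Z-t)^+\le\min(\|Z\|_8,\|Z\|_8^8/t^7)$. So the term indexed by $d$ has expectation at most
$$C\beta d_0\min\big\{(d/d_0)^{1-\gamma},\ (d_0/d)^{8\gamma-1}\big\}.$$
Both exponents are at least $1/2$, so the sum over powers of two is at most $C\beta d_0$. ∎

**Lemma 5.** Let $R$ and $S$ be independent random sets, each containing every $e$ independently with probability $x_e$. For $\beta>0$, put
$$\Delta_\beta=\max_{T\text{ flat}}\big(R(T)-S(T)-\beta r(T)\big).$$
If $x\in P(mr)$ for an integer $m\ge1$, then
$$\mathbb E\,N_{m+\beta}(R)\le C\,x(E)/\beta,\tag{6}$$
$$\mathbb E\,\Delta_\beta\le C\,x(E)\Big(\frac m{\beta^3}+\frac1m\Big).\tag{7}$$

*Proof.* Condition on $U=R\triangle S$. On $U$, the vector $\sigma=R-S$ consists of independent uniform signs. If $T$ is a flat of $M$, then $T\cap U$ is a flat of $M|U$ of no larger rank. Since $\mathbb E|U|\le2x(E)$, Lemma 4 gives $\mathbb E\Delta_\beta\le Cx(E)/\beta$. This proves (6), because
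$$N_{m+\beta}(R)\le\max_{T\text{ flat}}\big(R(T)-x(T)-\beta r(T)\big)\le\mathbb E[\Delta_\beta\mid R].$$

For (7), select $U'\subseteq U$ greedily in $M^{4m}$, in a fixed order. Then
$$|U\setminus U'|=N_{4m}(U)\le N_{2m}(R)+N_{2m}(S),$$
which has expectation at most $Cx(E)/m$ by (6). Also,
$$\Delta_\beta\le|U\setminus U'|+\max_{T\text{ flat of }M|U'}\big(\sigma(T)-\beta r(T)\big).$$
The set $U'$ depends only on $U$, and $|T|\le4m\,r(T)$ for $T\subseteq U'$. The second bound of Lemma 4 now gives (7). ∎

## 4. The almighty adversary: proof of Theorem 1

We first allow the algorithm slightly more capacity.

**Proposition 6.** There is an absolute constant $C_0$ with the following property. Let $V_e\ge0$ be independent, with $W=\sum_e\mathbb EV_e<\infty$. Suppose the vector $x_e=\Pr[V_e>0]$ lies in $P(kr)$. Then there is an online algorithm whose accepted set always lies in $P((k+C_0\sqrt k)r)$, and for which
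$$\mathbb E\Big[\max_\pi\sum_{e\text{ rejected under }\pi}V_e\Big]\le C_0W/\sqrt k .$$

*Proof of Theorem 1 from Proposition 6.* Let $k'=k-\lceil C_0\sqrt k\rceil$. If $k'<1$, the theorem is trivial for large $C$. Otherwise take functions $\alpha_e$ attaining $\mathrm{EA}$. Using independent coins, set $V_e=v_e$ with probability $(k'/k)\alpha_e(v_e)$, and $V_e=0$ otherwise.

Proposition 6 applies with $k'$ in place of $k$ and with $W=(k'/k)\mathrm{EA}$. The accepted set is independent in $M^k$. Its expected value under the worst order is at least
$$\frac{k'-C_0\sqrt{k'}}k\,\mathrm{EA}\ge\Big(1-\frac{2C_0+1}{\sqrt k}\Big)\mathrm{EA}.\qquad∎$$

The rest of this section proves Proposition 6.

### 4.1 Scales

Let $L\ge1$ be the least integer with $4^L\ge k$, and put $b=2^L$. Then $\sqrt k\le b\le2\sqrt k$.

Put $u_e=\mathbb EV_e$, and delete the elements with $u_e=0$. Apply Lemma 2 to $h=r$ and $u$. For $e$ in the block $E_s$, let $j(e)=\lceil\log_2\tau_s\rceil$. For $j\in\mathbb Z$, define
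$$G_j=\{e:j(e)\ge j\},\qquad D_j=G_j\setminus G_{j+1}.$$
Each $G_j$ belongs to the chain of Lemma 2. That lemma and (1) give
$$u(T)\le2^j\,r(T\mid G_{j+1})\le2^jr(T)\qquad(T\subseteq D_j).\tag{8}$$
Let $d_s=r(E_s\mid H_{s-1})$. Since $\sum_s\tau_sd_s=W$,
$$\sum_{j\in\mathbb Z}2^jr(G_j)=\sum_sd_s\sum_{j\le\lceil\log_2\tau_s\rceil}2^j\le4W.\tag{9}$$

Elements with $V_e=0$ are rejected at no cost. An element with $V_e>0$ is *exceptional* if $V_e\ge2^{j(e)}/b$, and *ordinary* otherwise. The two kinds use separate capacity.

### 4.2 Exceptional elements

For each $j$, accept the exceptional elements of $D_j$ greedily in the $3b$-fold union of the minor $(M/G_{j+1})|D_j$. By (1), the set of all accepted exceptional elements lies in $P(3b\,r)$.

Fix $j$. In this subsection, $r_j$, $N_t$ and $F_t$ refer to that minor, which is loopless by (8). Let $X$ be the set of exceptional elements of $D_j$. By Markov's inequality, $\Pr[e\in X]\le bu_e/2^j$. By (8), these probabilities form a vector in $P(b\,r_j)$. So (6), with $m=\beta=b$, gives
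$$\mathbb E\,N_{2b}(X)\le C\,u(D_j)/2^j .$$
Let $F=F_{3b}(X)$. Since $X(F)\ge3b\,r_j(F)$, we have $N_{2b}(X)\ge b\,r_j(F)$.

Suppose $e$ is rejected in some order. Then $e$ lies in a set that is tight for a feasible subset of $X\setminus\{e\}$. By Lemma 3(4), $e\in F_{3b}(X\setminus\{e\})$. This last event does not involve the order and is independent of $V_e$. By Lemma 3(2), it implies $e\in F$. So the expected worst-order loss in $D_j$ is at most
$$\sum_{e\in D_j}u_e\Pr[e\in F]=\mathbb E\,u(F)\le2^j\,\mathbb E\,r_j(F)\le C\,u(D_j)/b .$$
Summing over $j$, the exceptional loss is at most $CW/b$.

### 4.3 Ordinary elements: the algorithm

**Classes and levels.** An ordinary element has *class* $i\in\mathbb Z$ if $2^i\le V_e<2^{i+1}$. In that case $j(e)-i>L$. Its *level* is
$$\ell=\min\{j(e)-i,\,2L\}\in\{L+1,\dots,2L\}.$$
All sums over $\ell$ below use this range. Let $R_{i,\ell}$ be the set of ordinary elements of class $i$ and level $\ell$, and let $R_i=\bigcup_\ell R_{i,\ell}$.

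For fixed $(i,\ell)$, elements belong to $R_{i,\ell}$ independently, and
$$R_{i,\ell}\subseteq G_{i+\ell},\qquad\big(\Pr[e\in R_{i,\ell}]\big)_e\in P(2^\ell r).\tag{10}$$
For $\ell<2L$, the second statement follows from Markov's inequality and (8) on $D_{i+\ell}$. For $\ell=2L$, it follows from $x\in P(kr)$. We also have
$$\sum_i2^i\,\mathbb E|R_i|\le W.\tag{11}$$

**Reservations.** Before any arrival, draw an independent copy of $(V_e)_e$. Define $S_{i,\ell}$ and $S_i$ from it in the same way. Scan $\bigcup_iS_i$ in decreasing order of class, and greedily select a set $S^*$ independent in $M^{k+b}$. Let $s_i$ be the indicator vector of $S^*\cap\bigcup_{i'>i}S_{i'}$.

**Capacities.** Put $\beta_\ell=\lceil(b2^\ell)^{1/3}\rceil$, and define
$$g_i(T)=(k+b)\,r(T)+\sum_\ell\beta_\ell\sum_{t=\ell+1}^{2L+1}r(T\mid G_{i+t}).$$
Since $\beta_\ell\le2b\cdot2^{-(2L-\ell)/3}$, we have
$$B:=\sum_\ell\beta_\ell\le Cb,\qquad(k+b)\,r\le g_i\le(k+Cb)\,r.\tag{12}$$
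Each $g_i$ satisfies the hypotheses of Lemma 1, and $s_i\in P(g_i)$.

In $g_i-g_{i-1}$ the inner sums telescope. Using $r(T)-r(G)\le r(T\mid G)\le r(T)-r(T\cap G)$, we obtain
$$\begin{aligned}g_i(T)-g_{i-1}(T)&=\sum_\ell\beta_\ell\big(r(T\mid G_{i+2L+1})-r(T\mid G_{i+\ell})\big)\\&\ge\sum_\ell\beta_\ell\,r(T\cap G_{i+\ell})-B\,r(G_{i+2L+1}).\end{aligned}\tag{13}$$

**The cascade.** Let $J=\max_ej(e)$. Every ordinary element has class below $J$. For each integer $i\le J$ there is a *filter* holding a set $A_i$, initially empty. When $e$ is offered to filter $i$:

- if $s_i+A_i+1_e\in P(g_i)$, the filter adds $e$ to $A_i$ and *passes* it;
- otherwise the filter rejects $e$.

An arriving ordinary element of class $i$ is offered to filters $i,i+1,\dots,J$ in turn, stopping at the first rejection. It is accepted if all of them pass it. **A filter keeps every element it has passed, even if a later filter rejects that element.**

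The accepted ordinary set is $A_J$. By (12) and Section 4.2, the whole accepted set lies in $P((k+Cb)r)$, as required.

### 4.4 Ordinary elements: the loss

Fix the values, the sample and an arbitrary order. Let $A_i$ denote the final sets. The set offered to filter $i$ is exactly the disjoint union $A_{i-1}\cup R_i$. By Lemma 1, there is a flat $T$ such that the number of elements rejected by filter $i$ is
$$n_i=s_i(T)+A_{i-1}(T)+R_i(T)-g_i(T).$$
The constraint maintained by filter $i-1$ gives
$$s_i(T)+|S^*\cap S_i\cap T|+A_{i-1}(T)\le g_{i-1}(T).$$
Subtracting eliminates the order-dependent set $A_{i-1}$:
$$n_i\le R_i(T)-S_i(T)+|S_i\setminus S^*|-\big(g_i(T)-g_{i-1}(T)\big).$$
Define
$$\Delta_{i,\ell}=\max_{T'\text{ flat of }M|G_{i+\ell}}\big(R_{i,\ell}(T')-S_{i,\ell}(T')-\beta_\ell\,r(T')\big).$$
Apply (13), and take $T'=T\cap G_{i+\ell}$ for each $\ell$. This gives
$$n_i\le\sum_\ell\Delta_{i,\ell}+|S_i\setminus S^*|+B\,r(G_{i+2L+1}).\tag{14}$$

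The right side of (14) does not depend on the order. Every element offered to filter $i$ has value below $2^{i+1}$. It therefore suffices to multiply each of the three terms by $2^{i+1}$, sum over $i$, and bound the expectation.

*First term.* By (10), we may apply (7) with $m=2^\ell$ and $\beta=\beta_\ell$. Both $m/\beta^3$ and $1/m$ are at most $1/b$. Hence $\mathbb E\Delta_{i,\ell}\le C\,\mathbb E|R_{i,\ell}|/b$. By (11), the total is at most $CW/b$.

*Second term.* Let $S_{\ge i}=\bigcup_{i'\ge i}S_{i'}$. The sample was scanned in decreasing order of class, so $|S_i\setminus S^*|\le N_{k+b}(S_{\ge i})$. Elements belong to $S_{\ge i}$ independently, with probability vector at most $x\in P(kr)$. By (6) and (11),
$$\sum_i2^{i+1}\,\mathbb E|S_i\setminus S^*|\le\frac Cb\sum_{i'}\mathbb E|R_{i'}|\sum_{i\le i'}2^{i+1}\le\frac{CW}b.$$

*Third term.* By (9) and (12),
$$\sum_i2^{i+1}B\,r(G_{i+2L+1})\le\frac B{b^2}\sum_j2^jr(G_j)\le\frac{CW}b.$$

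Together with Section 4.2 and $b\ge\sqrt k$, this proves Proposition 6. ∎

**Running time.** For explicit rational distributions of finite support, $\mathrm{EA}$ is a linear program whose separation problem is submodular minimization. The partition of Lemma 2 and every greedy test also reduce to submodular minimization. The number of filters an element visits is polynomial in the input length. This completes the proof of Theorem 1.

## 5. Contention resolution: proof of Theorem 2

### 5.1 A barrier function

Let $M$ be loopless of rank $d\ge1$, and let $a\in\mathbb R^E_{\ge0}$. On $t\ge0$, the function $t\mapsto N_t(a)$ is convex and piecewise linear. It has integer slopes in $[-d,0]$ and vanishes for large $t$. So there are unique numbers $\rho_1(a)\ge\dots\ge\rho_d(a)\ge0$ with
$$N_t(a)=\sum_{i=1}^d(\rho_i(a)-t)^+ .$$
These are the densities of the principal partition of $a$, listed with multiplicity. From the definition,
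$$\sum_i\rho_i=a(E),\qquad\rho_1=\max_{T\ne\emptyset}\frac{a(T)}{r(T)},$$
and $r(F_t(a))=|\{i:\rho_i>t\}|$ for all but finitely many $t$.

Let $\theta_e(a)=\sup\{t\ge0:e\in F_t(a)\}$, so that $0\le\theta_e(a)\le\rho_1(a)$. Define
$$\Phi(a)=\prod_{i=1}^d(k-\rho_i(a))^+,\qquad\varphi_e(a)=\begin{cases}\Phi(a)/(k-\theta_e(a))&\text{if }\Phi(a)>0,\\0&\text{otherwise.}\end{cases}$$
Note that $\Phi(0)>0$, and that $\Phi(a)>0$ implies $a\in P(kr)$.

**Lemma 7.** For all $a\ge0$, $e\in E$ and $z\in P(kr)$,
$$0\le\Phi(a)-\Phi(a+1_e)\le\varphi_e(a),\qquad0\le\varphi_e(a+1_e)\le\varphi_e(a),\tag{15}$$
$$\sum_e(z_e-a_e)\,\varphi_e(a)\le d\,\Phi(a).\tag{16}$$

*Proof.* If $\rho_1(a)\ge k$, all terms vanish. Assume $\rho_1(a)<k$. For $0\le\rho<k$,
$$\frac1{k-\rho}=\frac1k+\int_0^k\frac{\mathbf 1[t<\rho]}{(k-t)^2}\,dt.\tag{17}$$
Integrating (17) in $\rho$ from $0$ to $\rho_i$, and summing over $i$, gives
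$$\log\Phi(a)=d\log k-\frac{a(E)}k-\int_0^k\frac{N_t(a)}{(k-t)^2}\,dt .$$
The function $N_t$ is $1$-Lipschitz in $a_e$, and the integrand vanishes near $t=k$, locally uniformly in $a$. So we may differentiate under the integral. By Lemma 3(1), Lemma 3(2) and (17), the right derivative of $\log\Phi$ in $a_e$ is $-1/(k-\theta_e(a))$.

Write $\Phi(s)$, $\varphi(s)$ and $\theta(s)$ for the values of $\Phi$, $\varphi_e$ and $\theta_e$ at $a+s1_e$. The function $\rho_1$ is continuous and nondecreasing in $a_e$. Hence $\Phi(s)$ is positive on an interval $[0,s_0)$, tends to $0$ at $s_0$, and is $0$ from then on.

By Lemma 3(2) and 3(3), $\theta$ is nondecreasing and $1$-Lipschitz. So on $[0,s_0)$ we have $\Phi'=-\varphi$, the function $\log\varphi$ is locally Lipschitz, and almost everywhere
$$(\log\varphi)'=\frac{\theta'-1}{k-\theta}\le0 .$$
Thus $\varphi$ is nonnegative and nonincreasing on $[0,\infty)$, and $\Phi(a)-\Phi(a+1_e)=\int_0^1\varphi(s)\,ds$. This proves (15).

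For (16), first note that $(z-a)(E)\le\sum_i(k-\rho_i)$. For almost every $t\in(0,k)$, writing $F_t=F_t(a)$,
$$(z-a)(F_t)\le k\,r(F_t)-a(F_t)=(k-t)\,r(F_t)-N_t(a)=\sum_{i:\rho_i>t}(k-\rho_i).$$
Using (17) twice,
$$\begin{aligned}\sum_e\frac{z_e-a_e}{k-\theta_e(a)}&=\frac{(z-a)(E)}k+\int_0^k\frac{(z-a)(F_t)}{(k-t)^2}\,dt\\&\le\sum_i(k-\rho_i)\Big(\frac1k+\int_0^{\rho_i}\frac{dt}{(k-t)^2}\Big)=d.\qquad∎\end{aligned}$$

### 5.2 A distribution on feasible sets

The case $p=k$ is trivial, so assume $p<k$. Delete the elements with $x_e=0$; all $p$ matroids are then loopless. Put
$$\delta=\sqrt{p/k},\qquad y=(1-\delta)x.$$
Call a set feasible if it is independent in every $M_i^k$. Let $\mathcal K$ be the polytope of probability distributions $\mu$ on $2^E$ that are supported on feasible sets and satisfy
$$\mu(A\cup\{e\})\le x_e\big(\mu(A)+\mu(A\cup\{e\})\big)\qquad\text{for all }A\text{ and }e\notin A.\tag{18}$$
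Write $\mu_e=\Pr_{A\sim\mu}[e\in A]$.

**Lemma 8.** For every $w\in\mathbb R^E_{>0}$, some $\mu\in\mathcal K$ satisfies $\sum_ew_e\mu_e\ge(1-\delta)^2\sum_ew_ex_e$.

*Proof.* **Decomposition.** Put $u_e=w_ey_e$. Let $r$ be one of the $p$ rank functions. The function $h(T)=kr(T)-y(T)$ is submodular and is at least $\delta k\,r(T)$. Apply Lemma 2 to $h$ and $u$. On each block,
$$y(T)+u(T)/\tau_j\le k\,r(T\mid H_{j-1})\qquad(T\subseteq E_j).\tag{19}$$
In particular, the minor on $E_j$ obtained by contracting $H_{j-1}$ is loopless. Let $d_j$ be its rank. Summation by parts, with $\tau_{m+1}=0$, gives
$$u(E)=\sum_j(\tau_j-\tau_{j+1})\,h(H_j)\ge\delta k\sum_j(\tau_j-\tau_{j+1})\,r(H_j)=\delta k\sum_j\tau_jd_j .$$

Do this for all $p$ matroids, and index all the resulting minors by $\nu$. Minor $\nu$ has ground set $E_\nu$, rank $d_\nu$, number $\tau_\nu$, and functions $\Phi_\nu$ and $\varphi_{\nu,e}$ as in Section 5.1. Then
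$$\sum_\nu\tau_\nu d_\nu\le\frac p{\delta k}\,u(E)=\delta\,u(E).\tag{20}$$

**The distribution.** Let $R$ contain each $e$ independently with probability $y_e$. Define
$$\Psi(A)=\prod_\nu\Phi_\nu(A\cap E_\nu),\qquad Z=\mathbb E\,\Psi(R),\qquad\mu(A)=\Pr[R=A]\,\Psi(A)/Z .$$
Here $Z>0$, since $R=\emptyset$ has positive probability. By (1), $\mu$ is supported on feasible sets. By (15), $\Psi$ is nonincreasing, so (18) holds even with $y_e$ in place of $x_e$. Thus $\mu\in\mathcal K$.

**The marginals.** For $e\in E_\nu$, put
$$\Gamma_{\nu,e}(A)=\varphi_{\nu,e}(A\cap E_\nu)\prod_{\nu'\ne\nu}\Phi_{\nu'}(A\cap E_{\nu'}).$$
We have $\mu_e=y_e\,\mathbb E\Psi(R\cup\{e\})/Z$. Telescoping the product and using (15),
$$y_e-\mu_e=\frac{y_e}Z\,\mathbb E\big[\Psi(R)-\Psi(R\cup\{e\})\big]\le\frac{y_e}Z\sum_{\nu:\,e\in E_\nu}\mathbb E\,\Gamma_{\nu,e}(R).\tag{21}$$
Again by (15), adding $e$ to a set cannot increase $\Gamma_{\nu,e}$. Conditioning on $R\setminus\{e\}$ therefore gives
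$$\mathbb E\big[(\mathbf 1[e\in R]-y_e)\,\Gamma_{\nu,e}(R)\big]\le0 .$$
By (19), we may apply (16) in minor $\nu$ with $z=y+u/\tau_\nu$. Hence
$$\frac1{\tau_\nu}\sum_{e\in E_\nu}u_e\,\mathbb E\,\Gamma_{\nu,e}(R)\le\mathbb E\sum_{e\in E_\nu}\big(z_e-\mathbf 1[e\in R]\big)\Gamma_{\nu,e}(R)\le d_\nu Z .$$
Combining this with (21) and (20),
$$\sum_ew_e(y_e-\mu_e)\le\sum_\nu\tau_\nu d_\nu\le\delta\sum_ew_ey_e .$$
Since $y=(1-\delta)x$, the lemma follows. ∎

By compactness, Lemma 8 extends to all $w\ge0$. The minimax theorem then gives a single $\mu\in\mathcal K$ with
$$\mu_e\ge(1-\delta)^2x_e\qquad\text{for every }e.$$

### 5.3 The online scheme

Suppose the elements of $Q$ have arrived and $I\subseteq Q$ has been accepted. When $e$ arrives, let
$$q=\Pr_{A\sim\mu}[e\in A\mid A\cap Q=I].$$
Summing (18) over the sets $A\not\ni e$ with $A\cap Q=I$ shows that $q\le x_e$. If $e$ is active, accept it with probability $q/x_e$, using a fresh coin.

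Given the whole past and the online adversary's choice of $e$, the element $e$ is accepted with probability exactly $q$. The conditioning event therefore always has positive $\mu$-probability, so $I$ is always feasible.

For each fixed element $f$, the process $\Pr_\mu[f\in A\mid A\cap Q=I]$ is a martingale. It starts at $\mu_f$ and ends at the indicator that $f$ is accepted. So $f$ is accepted with probability $\mu_f\ge(1-\delta)^2x_f$.

For the prophet problem, take optimal ex-ante functions $\alpha_e$, with all $p$ constraints imposed. Declare $e$ active with probability $\alpha_e(v_e)$, so that $x_e=\mathbb E\alpha_e(v_e)$. Given the past, the expected reward from $e$ is $(q/x_e)\,\mathbb E[v_e\alpha_e(v_e)]$, and $\mathbb Eq=\mu_e$. The total is at least $(1-\delta)^2\,\mathrm{EA}$. This proves Theorem 2. ∎

## 6. The sharp bicriterion inequality

Let $X$ have independent coordinates $X_i\sim\mathrm{Ber}(p_i)$. Let $X^{(s)}$ have independent coordinates with laws $\mathrm{Ber}(\mathrm e^{-s}p_i)$. For monotone $1$-Lipschitz $f:\{0,1\}^n\to\mathbb R$ and $s\in(0,1]$, Alon et al. [AGP+25] prove that
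$$\Pr[f(X^{(s)})\ge\mathbb Ef(X)+t]\le\mathrm e^{-st}.$$

**Theorem 3.** For any $s>0$, let $\lambda>0$ solve $(\mathrm e^\lambda-1)/\lambda=\mathrm e^s$. For all such $f$ and all $t>0$,
$$\Pr[f(X^{(s)})\ge\mathbb Ef(X)+t]\le\mathrm e^{-\lambda t}.$$
For no $s$ can $\lambda$ be replaced by a larger number. We always have $\lambda>s$, and $\lambda=2s-O(s^2)$ as $s\to0$.

*Proof.* Put $q=\mathrm e^{-s}$, so that $q(\mathrm e^\lambda-1)=\lambda$. We show by induction on $n$ that
$$\mathbb E\,\mathrm e^{\lambda f(X^{(s)})}\le\mathrm e^{\lambda\mathbb Ef(X)}.$$
The case $n=0$ is trivial. Let $g(c)=\mathbb Ef(X_1,\dots,X_{n-1},c)$ and $a=g(1)-g(0)\in[0,1]$. Apply the induction hypothesis for each value of the last coordinate. Since $\mathrm e^{\lambda a}-1\le a(\mathrm e^\lambda-1)$,
$$\mathbb E\,\mathrm e^{\lambda f(X^{(s)})}\le\mathrm e^{\lambda g(0)}\big(1+qp_n(\mathrm e^{\lambda a}-1)\big)\le\mathrm e^{\lambda g(0)+\lambda p_na}=\mathrm e^{\lambda\mathbb Ef(X)} .$$
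Markov's inequality gives the tail bound.

For sharpness, take $f=\sum_iX_i$ with $p_i=m/n$, and let $n\to\infty$. Then $\mathbb Ef(X)=m$, and $f(X^{(s)})$ tends in law to a Poisson variable $Y$ of mean $qm$. Take $t=(q\mathrm e^\lambda-1)m$, which is positive. By Cramér's theorem, as $m\to\infty$,
$$-\log\Pr[Y\ge q\mathrm e^\lambda m]=m\big(\lambda q\mathrm e^\lambda-q(\mathrm e^\lambda-1)\big)+o(m)=\lambda t+o(t).$$
The last two assertions follow from $(\mathrm e^\lambda-1)/\lambda<\mathrm e^\lambda$ and $s=\lambda/2+O(\lambda^2)$. ∎
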